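# Spectra of crossing events and sharp noise sensitivity in three-dimensional percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_L$ be the $\pm1$-indicator of a left-right crossing of a cube of side $2L$ in critical bond percolation on $\mathbb Z^3$, and let $\alpha(L)$ be the probability that two distinct clusters join the unit box to distance $L$. We prove that $f_L$ exhibits sharp noise sensitivity and sharp noise instability at time-scale $1/(L^3\alpha(L))$. This is the three-dimensional counterpart of the planar theorem of Garban, Pete and Schramm. Sensitivity follows from a polynomial lower tail estimate for the spectral sample, valid in arbitrary domains. Along the way we prove quasi-multiplicativity of $\alpha$ and Kesten's relation between $\alpha$ and the critical window. Besides classical tools, we use a path inequality of Feng and two static one-cluster estimates from a preprint of Guo, Li and Zeng.

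**AMS 2020 Classification:** 60K35, 82B43, 82C43.

## 1 Introduction

### 1.1 Overview

In this paper we determine how much noise is needed to decorrelate the crossings of critical percolation in three dimensions. Let $\omega$ be Bernoulli bond percolation on $\mathbb Z^3$ at $p_c$, and let $\omega^t$ be the configuration obtained at time $t$ when every edge is resampled at rate one. A $\pm1$-valued function of finitely many edges has an expansion
$$f=\sum_S\hat f(S)\prod_{e\in S}\xi_e,\qquad \xi_e=\frac{\omega_e-p_c}{\sqrt{p_c(1-p_c)}}.$$
Its **spectral sample** $\mathscr S_f$ is the random set with $\mathbb P(\mathscr S_f=S)=\hat f(S)^2$. One has
$$\operatorname{Cov}(f(\omega),f(\omega^t))=\mathbb E\big[e^{-t|\mathscr S_f|};\ \mathscr S_f\neq\emptyset\big].\tag{1.1}$$
The mean of $|\mathscr S_f|$ is proportional to the mean number of pivotal edges. One therefore expects decorrelation as soon as the noise reaches many pivotal edges. To prove this, one must control the lower tail of $|\mathscr S_f|$.

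In the plane, noise sensitivity of crossings was discovered by Benjamini, Kalai and Schramm [4] and made polynomial by Schramm and Steif [16]. The sharp time-scale was found by Garban, Pete and Schramm [7], and Tassion and Vanneuville [17] gave a second proof. Vanneuville [18] treated Voronoi percolation. Bhattacharjee, Peccati and Yogeshwaran [5] introduced spectral point processes for Poisson functionals. They proved sharp noise instability for the planar Boolean model, and sharp noise sensitivity for Voronoi percolation under birth-death dynamics.

All these sharp results rest on quasi-multiplicativity of the four-arm probability, which goes back to Kesten [11] and uses planarity throughout. Outside the plane, sharp results are known for the complete graph [13] and for hierarchical lattices [3]. On $\mathbb Z^3$, Feng's polynomial one-arm bound [6] combined with [16] gives decorrelation at times $L^{-c}$ for some small $c>0$. To our knowledge, the correct time-scale has not been established for nearest-neighbour crossings in any dimension $d\ge3$.

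### 1.2 Main results

Write $\Lambda_R=[-R,R]^3\cap\mathbb Z^3$. The **annulus** $\Lambda_{r,R}$ is the graph formed by the edges of $\Lambda_R$ that are not edges of $\Lambda_r$. The **two-arm event** $\mathcal D(r,R)$ says that two distinct open clusters of this graph join $\partial\Lambda_r$ to $\partial\Lambda_R$. In the plane, this would be the alternating four-arm event. Set
$$\alpha(r,R)=\mathbb P_{p_c}(\mathcal D(r,R)),\qquad \alpha(R)=\alpha(1,R),\qquad a(R)=R^3\alpha(R).$$
Let $f_L$ be the $\pm1$-indicator that an open path in $\Lambda_L$ joins its left and right faces.

**Theorem 1.1.** *The variance of $f_L$ is bounded away from zero, and the following hold.*

*(i) There are $c,C>0$ such that, for all $L\geq1$ and $t>0$,*
$$\operatorname{Cov}(f_L(\omega),f_L(\omega^t))\le C\,\big(tL^3\alpha(L)\big)^{-c}.$$

*(ii) If $t_LL^3\alpha(L)\to0$, then $\mathbb P(f_L(\omega)\ne f_L(\omega^{t_L}))\to0$.*

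In the terminology of [5], $f_L$ thus exhibits both **sharp noise sensitivity** and **sharp noise instability** at time-scale $1/(L^3\alpha(L))$. Part (i) follows from a spectral estimate that requires no regularity of the domain.

**Theorem 1.2 (Lower tail of the spectral sample).** *There are $c,C>0$ with the following property. Let $H$ be any subgraph of $\Lambda_L$, let $X,Y\subset\Lambda_L$ be at distance at least $L$, and let $f$ be the $\pm1$-indicator that $X$ and $Y$ are connected in $H$. Then, for all $k\geq1$,*
$$\mathbb P(0<|\mathscr S_f|\le k)\le C\,(k/a(L))^c.$$

The geometric ingredient is the next result. Let $L_\varepsilon(p)$ be the least $n$ such that $\mathbb P_p(\Lambda_{2n}\leftrightarrow\partial\Lambda_{3n})\le\varepsilon$.

**Theorem 1.3 (Quasi-multiplicativity and the critical window).**

*(i) For $1\le r\le R$, one has $\alpha(R)\asymp\alpha(r)\alpha(r,R)$ and $\alpha(2R)\asymp\alpha(R)$.*

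*(ii) There is $c>0$ such that $a(R)\gtrsim(R/r)^ca(r)$ for $1\le r\le R$.*

*(iii) For every small fixed $\varepsilon>0$, one has $(p_c-p)\,a(L_\varepsilon(p))\asymp1$ as $p\uparrow p_c$.*

**Remark 1.4.** (i) The recent results that we use are stated as (H1)–(H3) in Section 2.1. Estimates (H1) and (H2) are main results of Guo, Li and Zeng [9]. Their proof uses an annulus estimate from a companion paper, which [9] lists as in preparation. Our theorems inherit this dependence, through (H1) and (H2) only.

(ii) Bond percolation is a Poisson functional, an edge being open when it carries a Poisson point. For $t\le1$, the birth-death dynamics of [5] at time $t$ produces the pair $(\omega,\omega^{t'})$ with $t'\asymp t$. So Theorem 1.1 also holds for that dynamics. We do not treat the Boolean model in $\mathbb R^3$, and we do not identify the optimal exponent in Theorem 1.2.

The proof has two main parts. The first replaces planar duality. Once one cluster has been revealed, a closed barrier in the remaining graph stops every other cluster and leaves the revealed one untouched. Alternating between two clusters in this way, and using Feng's inequality to extend them, we steer both while keeping them distinct.

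The second part avoids arm estimates for pairs of correlated configurations, which are needed in [7] and [17]. We freeze the edges missed by the noise. Above the correlation length, a typical annulus can then be blocked by closing a bounded number of the remaining edges. The crossing function of these edges therefore has small revealment, and a bound on its first Fourier level suffices.

We borrow the scheme of arm separation from [11], the stability induction from [7], the use of pivotal edges along a connection from Menshikov [14], and the revealment bound from [16]. Applying revealment after freezing part of the randomness appears in [1].

Section 2 collects the static inputs. Sections 3 and 4 prove Theorem 1.3, and Section 5 proves Theorems 1.1 and 1.2. Two appendices contain auxiliary proofs.

## 2 Preliminaries on critical percolation

### 2.1 Notation and external inputs

Distances refer to the supremum norm $\|\cdot\|$. We put $\Lambda_r(z)=z+\Lambda_r$ and $\partial\Lambda_r=\{\|x\|=r\}$, and we omit integer parts. The relation $X\leftrightarrow Y$ includes the case $X\cap Y\neq\emptyset$. The cluster of a set is the union of the clusters of its vertices, with their open edges. An annulus event whose outer radius does not exceed its inner radius is the sure event.

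Let $\pi_q(r,R)=\mathbb P_q(\Lambda_r\leftrightarrow\partial\Lambda_R)$ and $\pi_q(R)=\pi_q(0,R)$, and define $\alpha_q$ at parameter $q$ as above. The subscript is dropped at $p_c$. Positive constants $c,C$ may change from line to line, and $\lesssim,\gtrsim,\asymp$ hide such constants.

We use the FKG, BK and Reimer inequalities, Russo's formula and exponential decay below $p_c$ (see [8, 15]). We also use the classical bound $\pi(n,2n)\ge c$ (see [10, Ch. 5]) and the fact that $\pi(n)\to0$ (see [6, Theorem 1]). The other inputs are the following.

**(H1) One-arm quasi-multiplicativity** [9]. For $1\le r\le R$, one has $\pi(r,R)\asymp\pi(R)/\pi(r)$.

**(H2) Confined two-point function** [9]. There are $c_1>0$ and an integer $K_0$ such that, for $x\neq0$,
$$\mathbb P_{p_c}(0\leftrightarrow x\text{ in }\Lambda_{K_0\|x\|})\ge c_1\pi(\|x\|)^2.$$

**(H3) Path inequality** [6, Theorem 2]. For independent bond percolation with arbitrary parameters on a finite graph, and vertex sets $X,B,T$,
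$$\mathbb P(X\leftrightarrow B,\ X\nleftrightarrow T)\le\mathbb P(X\leftrightarrow B)\,\max_\gamma\mathbb P(X\cup\gamma\nleftrightarrow T)^{1/3}.$$
The maximum is over deterministic paths from $X$ to $B$, regarded as vertex sets. In [6], $X$ is a vertex outside $B$. The form above follows by contracting $X$, and is trivial if $X$ meets $B$.

Note that (H1) gives $\pi(2n)\asymp\pi(n)$, and $\pi(n,Mn)\ge c(M)$.

### 2.2 Gluing and blocking

The next three lemmas concern a single cluster. They may overlap with [9] and its companion, and we claim no novelty for them. Appendix A derives them from (H1)–(H3).

**Lemma 2.1.** *One has $\sum_{s\le R}\pi(s)\lesssim R\pi(R)$.*

Call $q\in[p_c/2,p_c]$ **$R$-good** if
$$\mathbb P_q(0\leftrightarrow x\text{ in }\Lambda_{2K_0\|x\|})\ge\tfrac12c_1\pi(\|x\|)^2\qquad\text{for }1\le\|x\|\le R.$$
Thus $p_c$ is $R$-good for every $R$. Put $K_*=12K_0+3$. An **$s$-corridor** is a sequence $z_0,\dots,z_k$ with $\|z_i-z_{i-1}\|\le s$. Its **boxes** are the $\Lambda_{K_*s}(z_i)$.

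**Lemma 2.2 (Gluing).** *Let $q$ be $6s$-good. Let $\mathbb P$ be a product measure with parameter $q$ in the boxes of an $s$-corridor, and arbitrary parameters elsewhere. Suppose that each connected component of $X$, and of $Y$, either has diameter at least $s$ or misses every $\Lambda_{2s}(z_i)$. Then*
$$\mathbb P(X\leftrightarrow Y)\ge c^{k+1}\,\mathbb P(X\leftrightarrow\Lambda_s(z_0))\,\mathbb P(Y\leftrightarrow\Lambda_s(z_k)).$$

**Lemma 2.3 (Blocking).** *For $q\le p_c$, with probability at least $c(M)>0$, no open path of diameter at least $n$ meets $\Lambda_{Mn}$. Consequently:*

*(a) $\pi(r,R)\lesssim(r/R)^c$ for some $c\in(0,1)$;*

*(b) the maximal number of edge-disjoint open paths of diameter at least $n$ that meet $\Lambda_{Mn}$ has expectation at most $C(M)$.*

## 3 Quasi-multiplicativity — proof of Theorem 1.3(i)

Given finite sets $X,Y$ disjoint from $\Lambda_r(z)$, define
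$$\operatorname{Piv}(z,r)=\{X\leftrightarrow\Lambda_r(z),\ Y\leftrightarrow\Lambda_r(z),\ X\nleftrightarrow Y\text{ without the edges of }\Lambda_r(z)\}.$$
Put $K=16K_*$. The next two statements share the following setting. The parameter $q$ is $Kr$-good. The product measure $\mathbb P$ has parameter $q$ in $\Lambda_{2Kr}$, arbitrary parameters elsewhere, and almost surely finite clusters. The sets $X,Y$ miss $\Lambda_{2Kr}$.

**Lemma 3.1 (Contact).** *Let $\mathrm{Con}$ be the event that $X\nleftrightarrow Y$ and some edge of $\Lambda_{Kr}$ has one endpoint in each of their clusters. Then $\mathbb P(\mathrm{Con})\gtrsim\mathbb P(\operatorname{Piv}(0,8r))$.*

**Proposition 3.2 (From boxes to edges).** *For all $\varepsilon,\theta>0$ there are $C,r_0$ such that, if $r\ge r_0$ and $\alpha_q(4r)\ge\theta\alpha_q(r)$, then*
$$\mathbb P(\operatorname{Piv}(0,r))\le\frac{C}{\alpha_q(r)}\,\mathbb P(\operatorname{Piv}(0,1))+\varepsilon\sum_{z\in r\mathbb Z^3\cap\Lambda_{Kr}}\mathbb P(\operatorname{Piv}(z,r)).\tag{3.1}$$

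We first deduce the theorem, and prove these statements in the following subsections.

*Proof of Theorem 1.3(i).* Independence gives $\alpha(R)\le\alpha(r)\alpha(r,R)$. Also, $\alpha(r,R)$ increases in $r$ and decreases in $R$.

STEP 1: We claim that
$$\alpha(r,R)\gtrsim(r/R)^3.\tag{3.2}$$
Take critical percolation in $\Lambda_{4KR}$, with $X=\Lambda_R(-3KRe_1)$ and $Y=-X$. Ask that $X$ reach $\Lambda_{8R}$ in $\{x_1<-R\}$, that $Y$ reach it in $\{x_1>R\}$, and that the slab $\{|x_1|\le R\}$ not be crossed. These events are independent, and their probabilities are bounded below by Lemmas 2.2 and 2.3. So $\mathbb P(\operatorname{Piv}(0,8R))\geq c$, and Lemma 3.1 gives $\mathbb P(\mathrm{Con})\ge c$. A contact forces one of $C(R/r)^3$ translates of $\mathcal D(r,R)$. This proves (3.2).

STEP 2: Suppose that $r$ is large and $\alpha(4r)\ge\theta\alpha(r)$. Let $N$ count the crossing clusters of $\Lambda_{3Kr,R}$. On $\mathcal D(r,R)$ we have $N\ge2$.

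Each of the two arms can be chosen to meet only one of these $N$ clusters: follow it from $\Lambda_r$ until it first meets one, and continue inside that cluster. The two arms and the closed edges witness $\mathcal D(r,R)$. Hence Reimer's inequality gives
$$\mathbb P(\mathcal D(r,R),N\ge3)\le\alpha(r,R)\pi(3Kr,R)\le\tfrac12\alpha(r,R)$$
when $R/r$ is large.

Condition on a configuration of $\Lambda_{3Kr,R}$ with $N=2$. Let $X,Y$ be its two crossing clusters, and delete all edges outside $\Lambda_R$. Then $\operatorname{Piv}(0,r)=\mathcal D(r,R)$ and $\operatorname{Piv}(0,1)\subset\mathcal D(1,R)$. Each $\operatorname{Piv}(z,r)$ in (3.1) implies a translate of $\mathcal D(r,R-Kr)$. Averaging (3.1), with $\varepsilon$ small, yields
$$\alpha(r,R)\le C\frac{\alpha(R)}{\alpha(r)}+\tfrac12\alpha(r,R-Kr).$$
Iterate $\lfloor R/(2Kr)\rfloor$ times. By (3.2), the exponentially small remainder can be absorbed on the left. So, for large $R/r$,
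$$\alpha(r)\alpha(r,R)\le C(\theta)\,\alpha(R/2).\tag{3.3}$$

STEP 3: Call a large integer $k$ regular if $\alpha(4^{k+1})\ge4^{-4}\alpha(4^k)$. Regular integers exist by (3.2). If $k$ is regular, then (3.2), (3.3) and monotonicity give
$$\alpha(4^{k+j})\gtrsim4^{-3j}\alpha(4^k)\qquad(j\ge0).$$
Thus the next regular integer is within bounded distance of $k$, and the same display gives $\alpha(2R)\gtrsim\alpha(R)$ for all $R$. Now (3.3) applies to all large $r$ with one value of $\theta$. Bounded values of $r$ or of $R/r$ are covered by monotonicity and doubling. ∎

### 3.1 Fences and contacts — proof of Lemma 3.1

Suppose that the cluster $\mathcal C$ of some set has been revealed in some subgraph. The edges not touching $\mathcal C$ retain their product law.

For $Z\subset\Lambda_{8r}$ and $\delta\le8r$, to **fence off $Z$ at distance $\delta$** means to require that no open path avoiding $\mathcal C$ joins $Z$ to a vertex at distance $\delta$ from $Z$. By Lemma 2.3, this has conditional probability at least $c(r/\delta)$. It is independent of all edges whose endpoints are both at distance at least $\delta$ from $Z$. It does not alter $\mathcal C$.

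*Proof of Lemma 3.1.* Delete the edges of $\Lambda_{8r}$ and reveal the cluster of $X$. On $\operatorname{Piv}(0,8r)$, this cluster meets $\Lambda_{8r}$ and misses $Y$, and $Y$ reaches $\Lambda_{16r}$ off it. Keep these requirements, and fence off $\Lambda_{8r}$ at distance $8r$.

The cluster of $Y$ then misses $\Lambda_{8r}$, so restoring the deleted edges does not change it. Hence the following event has probability at least $c\,\mathbb P(\operatorname{Piv}(0,8r))$: the full cluster $\mathcal B$ of $Y$ meets $\Lambda_{16r}$ and misses $X$, and $X\leftrightarrow\Lambda_{8r}$.

Now condition only on such a cluster $\mathcal B$. It contains a path $T$ crossing $\Lambda_{16r,32r}$. Define a product measure $\mathbb Q$ from $\mathbb P$ by deleting the edges that touch $\mathcal B$ and are not edges of $\Lambda_{Kr}$. Lemma 2.2, with $s=16r$ and $k=0$, gives
$$\mathbb Q(X\leftrightarrow T)\gtrsim\mathbb Q(X\leftrightarrow\Lambda_{16r})\ge\mathbb P(X\leftrightarrow\Lambda_{8r}\mid\mathcal B).$$
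Under $\mathbb Q$, a path from $X$ to $T$ first enters $\mathcal B$ through an edge of $\Lambda_{Kr}$. Before that, it uses no edge touching $\mathcal B$. So the left side is at most $\mathbb P(\mathrm{Con}\mid\mathcal B)$. Average over $\mathcal B$. ∎

### 3.2 Separation of two clusters

We treat inner and outer arms together. For $r\le\rho\le4r$, define a graph $G_\rho$, a level set $\mathsf L_\rho$, and terminals $\mathsf X,\mathsf Y$ as follows.

- *Inner case:* $G_\rho=\Lambda_{1,\rho}$ and $\mathsf L_\rho=\partial\Lambda_\rho$. The terminals are two vertices $x,y\in\partial\Lambda_1$.
- *Outer case:* $G_\rho$ is $\mathbb Z^3$ without the edges of $\Lambda_{9r-\rho}$, and $\mathsf L_\rho=\partial\Lambda_{9r-\rho}$. The terminals are $X,Y$.

Let $E_\rho$ be the event that, in $G_\rho$, both terminals reach $\mathsf L_\rho$ and they are not connected to each other.

Given $s$, put $\delta=100K_*s$. Consider triples $(\rho,w,w')$ with $2r\le\rho\le3r-\delta$, $w\in\mathsf L_\rho$, $w'\in\mathsf L_{\rho+\delta}$ and $\|w-w'\|\ge8\delta$. The event $\operatorname{Sep}(\rho,w,w')$ requires that
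$$\mathsf X\nleftrightarrow\mathsf Y\text{ in }G_{\rho+\delta},\qquad \mathsf Y\leftrightarrow\Lambda_s(w)\text{ in }G_\rho,\qquad \mathsf X\leftrightarrow\Lambda_s(w')\text{ in }G_{\rho+\delta}\setminus\Lambda_{9\delta}(w).$$

**Lemma 3.3.** *For every $\varepsilon>0$ one can fix the ratio $s/r$, arbitrarily small, and a constant $C$ such that, in both cases and for all large $r$,*
$$\mathbb P(E_{4r})\le C\max_{\rho,w,w'}\mathbb P(\operatorname{Sep}(\rho,w,w'))+\varepsilon\,\mathbb P(E_r).$$

*Proof.* We will choose $b<r/10$, and then $\delta<b/40$, both proportional to $r$. Let $\rho_j=2r+20\delta j$ for $0\le j<J=\lfloor r/(20\delta)\rfloor$. Condition on a configuration of $G_r$ in $E_r$.

Call $j$ *narrow* if the cluster of $\mathsf Y$ in $G_{\rho_j}$ meets $\mathsf L_{\rho_j}$ in a set of diameter at most $b$. Given this cluster, a continuation to $\mathsf L_{4r}$ must leave from that set and travel distance $r/2$ on unrevealed edges. So the conditional probability that $j$ is narrow and $E_{4r}$ occurs is at most $\pi(b,r/2)$. By Markov's inequality, the conditional probability that $E_{4r}$ occurs with at least $J/3$ narrow indices is at most $3\pi(b,r/2)$. Fix $b/r$ so that this is below $\varepsilon/2$.

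On $E_{4r}$, choose a self-avoiding open path from $\mathsf X$ to $\mathsf L_{4r}$. Its $j$-th arc runs from its first visit to $\mathsf L_{\rho_j-10\delta}$ to its first visit to $\mathsf L_{\rho_j+\delta}$. These arcs are disjoint. Call $j$ *long* if its arc has diameter greater than $b/2$.

Each long arc begins with a path of diameter at least $b/4$ that uses only edges of $G_{4r}\setminus G_r$. By Lemma 2.3(b), the number of long indices has conditional expectation at most $C(r/b)$. Fix $\delta/r$ so small that there are at least $J/3$ of them with conditional probability below $\varepsilon/2$.

On the rest of $E_{4r}$, some $j$ is neither narrow nor long. Then $\mathsf Y$ reaches, in $G_{\rho_j}$, two points of $\mathsf L_{\rho_j}$ at distance greater than $b$. For one of these points, say $w_0$, the $j$-th arc misses $\Lambda_{10\delta}(w_0)$. The earlier part of the path also misses this box, since it has not yet reached level $\rho_j-10\delta$.

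Round $w_0$ and the endpoint of the arc to $s$-nets of their level sets. This gives one of a bounded number of events $\operatorname{Sep}(\rho_j,w,w')$. ∎

### 3.3 Proof of Proposition 3.2

Fix an inner event $\mathrm{Sep}^{\rm in}=\operatorname{Sep}(\rho,w,w')$ and an outer event $\mathrm{Sep}^{\rm out}=\operatorname{Sep}(\sigma,v,v')$, with the same $s$. We claim that
$$\mathbb P(\operatorname{Piv}(0,1))\ge c(r/s)\,\mathbb P(\mathrm{Sep}^{\rm in})\,\mathbb P(\mathrm{Sep}^{\rm out}).\tag{3.4}$$

Draw a curve $\Gamma_Y$ from $w$ to $v$ and a curve $\Gamma_X$ from $w'$ to $v'$. Take them radial outside the shell $\{4r\le\|\cdot\|\le5r\}$, of length at most $Cr$, and at mutual distance at least $\delta$. This is possible because their endpoints are $8\delta$ apart and $\delta/r$ is small. Follow each curve by an $s$-corridor with at most $Cr/s$ steps.

Let $T_i$ be the set of vertices within distance $i\delta/10$ of $\Gamma_Y$, and put
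$$Z=\{\rho+\delta/2\le\|\cdot\|\le9r-\sigma-\delta/2\}\setminus T_2.$$
The boxes of the $Y$-corridor lie in $T_1$, and those of the $X$-corridor lie in $Z$.

Let $G$ be $\mathbb Z^3$ without the edges of $\Lambda_1$. Let $G'$ be the union of the inner graph $G_{\rho+\delta}$ and the outer graph $G_{\sigma+\delta}$. Write $\mathcal X=\{x\}\cup X$ and $\mathcal Y=\{y\}\cup Y$. Let $I_X$ and $I_Y$ denote the pairs of connections that the two separation events require from $\mathcal X$ and from $\mathcal Y$. The paths in $I_X$ avoid $T_4$. By independence, the product in (3.4) is the probability of
$$I_X\cap I_Y\cap\{\mathcal X\nleftrightarrow\mathcal Y\text{ in }G'\}.$$
Each of the next steps replaces the current event by a new one, losing at most a factor $c(r/s)$.

STEP 1: *Clearing the $Y$-corridor.* Condition on the cluster of $\mathcal Y$ in $G'$, and fence off $T_3$ at distance $\delta/10$. The fence is conditionally independent of $I_X$. So we may require in addition that the cluster of $\mathcal X$ in $G'$ misses $T_3$.

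STEP 2: *Joining $y$ to $Y$.* Let $G''$ be $G'$ together with the edges of $T_3$. Condition now only on the cluster of $\mathcal X$ in $G'$. This determines $I_X$, and adding the edges of $T_3$ leaves the cluster unchanged.

Apply Lemma 2.2 off this cluster, using only the vertices in
$$\{\|\cdot\|\le\rho\}\cup T_1\cup\{\|\cdot\|\ge9r-\sigma\}.$$
The two connections in $I_Y$ are conditionally independent. So $y$ is joined to $Y$ in this region with at least $c(r/s)$ times the conditional probability of $I_Y$. Independently, fence off $Z$ at distance $\delta/10$.

The cluster of $\mathcal Y$ in $G''$ then misses $Z$. Every edge of $G\setminus G''$ has both endpoints in $Z$, so this is also its cluster in $G$. We have obtained the event that $I_X$ holds and that the cluster of $\mathcal Y$ in $G$ joins $y$ to $Y$ and misses $\mathcal X\cup Z$.

STEP 3: *Joining $x$ to $X$.* Condition only on the cluster of $\mathcal Y$ in $G$. It does not touch the boxes of the $X$-corridor. By Lemma 2.2, $x$ is joined to $X$ off this cluster with at least $c(r/s)$ times the conditional probability of $I_X$. Then $\operatorname{Piv}(0,1)$ occurs, which proves (3.4).

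To conclude, choose $x,y$ so that the inner event $E_{4r}$ has probability at least $26^{-2}\theta\alpha_q(r)$. The inner event $E_r$ has probability at most $\alpha_q(r)$. Lemma 3.3, with a sufficiently small $\varepsilon'$, therefore gives an inner triple with $\mathbb P(\mathrm{Sep}^{\rm in})\ge c\,\alpha_q(r)$. The outer case of the lemma and (3.4) give
$$\mathbb P(\operatorname{Piv}(0,5r))\le\frac{C}{\alpha_q(r)}\mathbb P(\operatorname{Piv}(0,1))+\varepsilon'\,\mathbb P(\operatorname{Piv}(0,8r)).$$
Finally, $\operatorname{Piv}(0,r)\subset\operatorname{Piv}(0,5r)$, and $\mathrm{Con}$ implies $\operatorname{Piv}(z,r)$ for some $z\in r\mathbb Z^3\cap\Lambda_{Kr}$. Lemma 3.1 now yields (3.1). ∎

## 4 The critical window — proof of Theorem 1.3(ii) and (iii)

Declare each edge **free** with probability $t$, independently of $\omega$ and of the other edges. Let $\mathcal M_t$ be the set of free edges. Let $\mathcal G_t$ be generated by $\mathcal M_t$ and the states of the non-free edges.

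Closing all free edges gives percolation with parameter $p_t=(1-t)p_c$. For $q\in[p_t,p_c]$, closing an independent random subset of them gives a configuration $\omega_q\leq\omega$ with parameter $q$.

Let $\mathcal U_t(r,R)\in\mathcal G_t$ be the event that $\mathcal D(r,R)$ holds for *some* assignment of states to the free edges, and let $u_t(r,R)$ be its probability. A free edge is **$m$-important** if the translate of $\mathcal U_t(1,m)$ centred at one of its endpoints occurs. A given edge is $m$-important with probability at most $2t\,u_t(1,m)$. Set
$$A(R)=\sum_{m=1}^Rm^2\alpha(m)\gtrsim a(R).$$

**Lemma 4.1 (Stability).** *There is $\eta\in(0,1/2)$ such that, if $tA(R)\le\eta$, then:*

*(a) $u_t(r,n)\lesssim\alpha(n)/\alpha(r)$ for $1\le r\le n\le R$;*

*(b) every $q\in[p_t,p_c]$ is $R$-good;*

*(c) $\alpha_q(n)\asymp\alpha(n)$ for these $q$ and all $n\le R$.*

**Lemma 4.2 (Thinning destroys larger crossings).** *There is $r_1$ such that, if $r\ge r_1$ and $tA(Kr)\le\eta$, then*
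$$\pi_{p_t}(2n,3n)\lesssim(t\,a(r))^{-C}\,\frac rn\qquad(n\ge r).$$

*Proof of Theorem 1.3(ii) and (iii).* By Lemmas 4.1(b) and 2.2,
$$tA(6n)\le\eta\quad\Longrightarrow\quad\pi_{p_t}(2n,3n)\ge c.\tag{4.1}$$
Take $t=\eta/A(R)$ and $n=R/6$. Comparing (4.1) with Lemma 4.2 gives
$$a(r)\lesssim(r/R)^cA(R)$$
for $r_1\le r\le R/K$. By doubling, this holds for all $r\le R$.

Since $A(R)=\sum_{m\le R}a(m)/m$, the terms with $m\le c'R$ contribute at most half of $A(R)$ when $c'$ is small. The other terms sum to at most $Ca(R)$. Therefore
$$A(R)\asymp a(R),\tag{4.2}$$
and (ii) follows. With $t_r=\eta/A(Kr)\asymp1/a(r)$, Lemma 4.2 becomes
$$\pi_{p_{t_r}}(2n,3n)\lesssim r/n\qquad(n\ge r\ge r_1).\tag{4.3}$$

For (iii), let $L=L_\varepsilon(p_t)$. Then (4.1) gives $t\,a(L)\gtrsim1$. Apply (4.3) with $r=c\varepsilon L$ and $n=L-1$. Minimality of $L$ forces $t<t_r\le C(\varepsilon)/a(L)$. ∎

### 4.1 Proof of Lemma 4.1

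(a) We prove $u_t(r,n)\le C_1\alpha(n)/\alpha(r)$ by induction on $n$ and, for fixed $n$, by downward induction on $r$. For $n\le100r$ the bound follows from doubling, if $C_1$ is large.

Suppose that an assignment $\omega'$ satisfies $\mathcal D(r,n)$, while $\omega$ fails $\mathcal D(8r,n/8)$. Change $\omega'$ into $\omega$ inside $\Lambda_{8r,n/8}$, one edge at a time. Some free edge $e$ destroys $\mathcal D(r,n)$. Either opening $e$ merges two crossing clusters, or closing $e$ splits one into two non-crossing parts. In both cases, when $e$ is closed, its endpoints lie in distinct clusters that each reach a boundary of $\Lambda_{r,n}$.

Let $z$ be an endpoint of $e$ and $m=\|z\|$. Then $\mathcal U_t(r,m/2)$, $\mathcal U_t(2m,n)$ and the translate of $\mathcal U_t(1,m/4)$ centred at $z$ all occur. These events involve disjoint sets of edges, none containing $e$. Hence
$$u_t(r,n)\le\alpha(8r,n/8)+Ct\sum_{m=8r}^{n/8}m^2\,u_t(r,m/2)\,u_t(1,m/4)\,u_t(2m,n).$$
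By Theorem 1.3(i) and induction, the right side is at most
$$\big(C_0+CC_1^3\,tA(n)\big)\frac{\alpha(n)}{\alpha(r)}.$$
Choose $C_1\ge2C_0$, and then $\eta$ small.

(b) Let $n=\|x\|\le R$. Suppose that $0\leftrightarrow x$ in $\Lambda_{K_0n}$ for $\omega$, but not in $\Lambda_{2K_0n}$ for $\omega_q$. Starting from $\omega_q$, reopen the $\omega$-open edges of the smaller box one at a time, until the connection appears in the larger box. Let $z$ be an endpoint of the last edge, and let $m=\min(\|z\|,\|z-x\|,n)$. This edge is free, and the translate of $\mathcal U_t(1,m/8)$ centred at $z$ occurs.

In addition, $\omega$ has arms from $0$ and from $x$. If $m=\|z\|\le n/8$, retain those parts of them that have probabilities $\pi(m/2)$, $\pi(2m,n/2)$ and $\pi(n/4)$. Proceed symmetrically near $x$. Otherwise, retain both arms up to distance $n/16$. The retained events are independent of the event at $z$, and by (H1) they cost at most $C\pi(n)^2$. (For bounded $m$, discard the events at bounded scales.)

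Summing over the edge bounds the loss of probability by $CtA(n)\pi(n)^2$. This proves (b) for small $\eta$.

(c) The upper bound follows from (a). For the lower bound, suppose that $\omega\in\mathcal D(1,2n)$ and $\omega_q\notin\mathcal D(1,n)$. Closing edges keeps clusters distinct. So some $x\in\partial\Lambda_1$ reaches $\partial\Lambda_{2n}$ in the annulus for $\omega$, but does not reach $\partial\Lambda_n$ for $\omega_q$.

Reopen first the $\omega$-open edges outside $\Lambda_n$, which does not change the cluster of $x$. Then reopen the others one at a time, until $x$ reaches $\partial\Lambda_{2n}$. If the last edge has an endpoint of norm $m\leq n$, the translate of $\mathcal U_t(1,m/4)$ centred there occurs. Moreover, $\omega$ satisfies $\mathcal D(1,m/2)$ and $\mathcal D(2m,2n)$. Summing as in (a),
$$\alpha_q(n)\ge\alpha(2n)-CtA(n)\alpha(n)\gtrsim\alpha(n)$$
for small $\eta$. ∎

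### 4.2 Proof of Lemma 4.2

Let $X=\Lambda_r$, $Y=\Lambda_r(y)$ and $h(y)=(1+\|y\|/r)^3$. For $q\in[p_t,p_c)$, define
$$\chi(q)=r^{-3}\sum_{y\in\mathbb Z^3}h(y)\,\mathbb P_q(X\leftrightarrow Y).$$
Call $z\in\mathbb Z^3$ *far* if $\Lambda_{2Kr}(z)$ misses $X\cup Y$, and put
$$\Sigma(q)=\sum_yh(y)\sum_{z\text{ far}}\mathbb P_q(\operatorname{Piv}(z,r)).$$
Both quantities are finite by exponential decay.

STEP 1: *Upper bound on $\Sigma$.* By Lemma 4.1, Proposition 3.2 applies at $q$ with an absolute $\theta$. Use it at every far $z$, with $\varepsilon=\frac12(2K+1)^{-3}$, and sum.

The error terms at far centres total at most $\Sigma/2$. For the remaining centres $z$, bound the pivotal event by $\{\Lambda_r(z)\leftrightarrow Y\}$ if $z$ is near $0$, and by $\{X\leftrightarrow\Lambda_r(z)\}$ if $z$ is near $y$. By translation invariance, these terms total at most $Cr^6\chi$.

Changing boundedly many edges shows that $\mathbb P_q(\operatorname{Piv}(z,1))$ is at most a constant times the expected number of edges of $\Lambda_1(z)$ that are pivotal for $X\leftrightarrow Y$. Russo's formula and Fatou's lemma now give, for almost every $q$,
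$$\Sigma\lesssim\frac{r^3\chi'}{\alpha(r)}+r^6\chi.\tag{4.4}$$

STEP 2: *Lower bound on $\Sigma$.* Fix $y$ with $R=\|y\|\ge10r$, and a translate $\mathbb L$ of $r\mathbb Z^3$. Assign to every edge a box $\Lambda_r(z)$, $z\in\mathbb L$, that contains it.

On $\{X\leftrightarrow Y\}$, list $X$, the pivotal edges in their order, and $Y$. By Menger's theorem, consecutive items are joined by two edge-disjoint open paths. One path from each pair, together with the pivotal edges, connects $X$ to $Y$. Call the other paths *spare*. The first spare path belongs to the box $X$. Each later one belongs to the box assigned to the pivotal edge at which it starts.

For each box $B$ that arises, let $\ell_B$ be the largest distance from its centre reached by its spare paths, truncated to lie in $[r,R]$. The spare paths and pivotal edges also connect $X$ to $Y$. Hence
$$R-2r\le\sum_B(2\ell_B+1).$$

If a far box $B=\Lambda_r(z)$ arises, then $\operatorname{Piv}(z,r)$ occurs. It is witnessed by the first connection and the closed edges, so disjointly from the spare paths. By Reimer's inequality,
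$$\mathbb P_q(B\text{ arises},\ \ell_B\ge\ell)\le\mathbb P_q(\operatorname{Piv}(z,r))\,\pi(r,\ell).$$
For the boundedly many other boxes, the same holds with $\mathbb P_q(X\leftrightarrow Y)$ as the first factor. Lemma 2.3(a) gives $\sum_{\ell\le R}\pi(r,\ell)\lesssim R(r/R)^c$. Taking expectations, and summing over the $r^3$ translates $\mathbb L$, we get
$$\sum_{z\text{ far}}\mathbb P_q(\operatorname{Piv}(z,r))\ge r^3\big(c(R/r)^c-C\big)\,\mathbb P_q(X\leftrightarrow Y).$$

The points with $\|y\|\le Mr$ contribute at most $CM^6$ to $\chi$. So, once $\chi$ exceeds a large constant, half of it comes from $\|y\|\ge cr\chi^{1/6}$. It follows that $\Sigma\gtrsim r^6\chi^{1+c}$.

STEP 3: By (4.4), we have $\chi'\gtrsim a(r)\chi^{1+c}$ whenever $\chi$ exceeds a large constant. Since $\chi$ is increasing, integration over $[p_t,p_c)$ gives
$$\chi(p_t)\lesssim(t\,a(r))^{-C}.$$
If $\Lambda_r$ reaches distance $n\geq 2r$, it is connected to at least $r^3$ boxes $\Lambda_r(y)$ with $\|y\|\ge n/2$. Thus $\pi_{p_t}(r,n)\lesssim(r/n)^3\chi(p_t)$. Covering $\partial\Lambda_{2n}$ by $C(n/r)^2$ boxes of radius $r$ finishes the proof. The case $n<2r$ is trivial. ∎

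## 5 Sharp noise sensitivity — proofs of Theorems 1.1 and 1.2

For $t\le1/2$, let $\ell(t)=\min\{r:A(r)\ge1/t\}$. The next lemma links the preceding geometry to the spectrum. It matters that $\varepsilon$ is arbitrarily small while the aspect ratio stays fixed.

**Lemma 5.1 (Blocking in a frozen environment).** *For every $\varepsilon>0$ there are $M,\kappa>0$ such that, whenever $n\ge M\ell(t)$,*
$$\mathbb P\Big(\mathbb P(\Lambda_n\nleftrightarrow\partial\Lambda_{4n}\mid\mathcal G_t)<\kappa\Big)\le\varepsilon.$$

*Proof.* Let $r=n/M_1$, where $M_1=M_1(\varepsilon)$ is large. Take $M$ so large that $r\ge\max(\ell(t),r_1)$. Then $t'=t_r\le t$, and we couple the free sets so that $\mathcal M_{t'}\subset\mathcal M_t$. For now, "free" refers to $\mathcal M_{t'}$.

Let $S$ be the set of $n/2$-important edges in $\Lambda_{2n,3n}$. By Lemma 4.1(a),
$$\mathbb E|S|\lesssim t'n^3u_{t'}(1,r)\lesssim M_1^3.$$
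By (4.3) and Markov's inequality, there is $k=k(\varepsilon)$ such that the following $\mathcal G_{t'}$-measurable event has probability at least $1-\varepsilon/2$: one has $|S|\le k$, and $\Lambda_{2n,3n}$ is not crossed when all free edges are closed.

On this event, closing $S$ blocks $\Lambda_{n,4n}$, whatever the states of the other free edges. Indeed, suppose that an assignment with $S$ closed has a crossing. Close its free edges in $\Lambda_{2n,3n}$, which destroys the crossing, and reopen them one at a time. The edge that restores the crossing is $n/2$-important, so it belongs to $S$. This is a contradiction.

Thus $Q'=\mathbb P(\Lambda_n\nleftrightarrow\partial\Lambda_{4n}\mid\mathcal G_{t'})$ is at least $2\kappa:=(1-p_c)^k$ with probability at least $1-\varepsilon/2$. The conditional probability in the statement equals $\mathbb E[Q'\mid\mathcal G_t]$. It can be below $\kappa$ only if $\mathbb P(Q'<2\kappa\mid\mathcal G_t)>1/2$, and this has probability at most $\varepsilon$. ∎

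### 5.1 Proof of Theorem 1.2

STEP 1: *Conditional one-arm decay.* Apply Lemma 5.1 with $\varepsilon=2^{-18}$, and put $n_0=M\ell(t)$. Assume $L\ge100n_0$, and let $J$ be maximal with $4^Jn_0\le L/10$.

Around each $z\in n_0\mathbb Z^3\cap\Lambda_{2L}$, consider the $J$ annuli with radii $4^jn_0$ and $4^{j+1}n_0$, for $0\le j<J$. Call an annulus bad if its conditional blocking probability is below $\kappa$. For fixed $z$ these events are independent. So at least half of the annuli are bad with probability at most $2^J\varepsilon^{J/2}=4^{-4J}$.

There are at most $C4^{3J}$ centres. Also, the crossings of the annuli around one centre are independent given $\mathcal G_t$. Hence, outside an event of probability $C4^{-J}$,
$$\max_{x\in\Lambda_L}\mathbb P\big(x\leftrightarrow\partial\Lambda_{L/3}(x)\mid\mathcal G_t\big)\le(1-\kappa)^{J/2}.$$
Writing $\Delta$ for this maximum, we obtain
$$\mathbb E\Delta\lesssim(\ell(t)/L)^c.\tag{5.1}$$
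This bound is trivial if $L<100n_0$.

STEP 2: *The first Fourier level.* Given $\mathcal G_t$, the function $f$ becomes a function $g$ of the free edges. Let $E_X$ be the set of free edges of $H$ at distance at least $L/3$ from $X$, and define $E_Y$ in the same way. For large $L$, these two sets cover all free edges of $H$.

Determine $g$ by exploring the cluster of $X$ in $H$, one edge at a time, and let $\mathcal Q$ be the set of queried edges. An edge of $E_X$ is queried with conditional probability at most $2\Delta$. Unqueried bits are centred given the exploration, and successive queried bits are martingale differences. By Cauchy–Schwarz,
$$\sum_{e\in E_X}\hat g(e)^2=\mathbb E\Big[g\sum_{e\in E_X\cap\mathcal Q}\hat g(e)\xi_e\ \Big|\ \mathcal G_t\Big]\le\Big(2\Delta\sum_{e\in E_X}\hat g(e)^2\Big)^{1/2}.$$
Exploring from $Y$ gives the same bound for $E_Y$. Thus $\sum_e\hat g(e)^2\le4\Delta$.

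STEP 3: *Return to the spectral sample.* One has
$$\hat g(e)=\sum_{S:\,S\cap\mathcal M_t=\{e\}}\hat f(S)\prod_{e'\in S\setminus\{e\}}\xi_{e'}.$$
By orthogonality,
$$\mathbb E\sum_e\hat g(e)^2=\mathbb E\big[t|\mathscr S_f|(1-t)^{|\mathscr S_f|-1}\big]\gtrsim\mathbb P\Big(\frac1{2t}\le|\mathscr S_f|\le\frac1t\Big).$$
If $\ell=\ell(t)\le L$, then $t\,a(\ell)\lesssim1$ and $a(L)\le(L/\ell)^3a(\ell)$. So $\ell/L\lesssim(t\,a(L))^{-1/3}$, and (5.1) gives
$$\mathbb P\Big(\frac1{2t}\le|\mathscr S_f|\le\frac1t\Big)\lesssim(t\,a(L))^{-c}.$$
If $\ell(t)>L$, or if $L$ is bounded, this inequality is trivial. Sum over $t=2^{-j}$ with $2\le2^j\le2k$. ∎

### 5.2 Proof of Theorem 1.1

For part (ii) we need to move the faces of the cube. The following lemma is proved in Appendix B.

**Lemma 5.2.** *Let $1\le s\le m\le L/100$ and $B=[-L-m,L+m]\times[-L+s,L-s]^2$. Then, for left-right crossings,*
$$\mathbb P_{p_c}(\Lambda_L\text{ is crossed})\le\mathbb P_{p_c}(B\text{ is crossed})+C\frac mL+C\frac{L^2s}{m^3}.$$

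*Proof of Theorem 1.1.* Lemma 2.2, applied along the axis of the cube, bounds the crossing probability away from zero. Lemma 2.3 bounds it away from one. Part (i) follows from (1.1) and Theorem 1.2, by summing over dyadic values of $t|\mathscr S_{f_L}|$.

For (ii), close all edges resampled by time $t$. The result lies below both $\omega$ and $\omega^t$, and has parameter at least $p_t$. Hence
$$\mathbb P(f_L(\omega)\ne f_L(\omega^t))\le2\big(\mathbb P_{p_c}(f_L=1)-\mathbb P_{p_t}(f_L=1)\big).\tag{5.2}$$

Suppose that $\omega$ crosses $B$, but $\omega_{p_t}$ does not cross $\Lambda_L$. Work in $B'=[-L-m,L+m]\times[-L,L]^2$. Starting from $\omega_{p_t}$, reopen the $\omega$-open edges that are not edges of $\Lambda_L$. There is still no crossing of $B'$. Then reopen those of $B\cap\Lambda_L$ one at a time.

Some edge creates a crossing of $B'$. It is at distance at least $s$ from every face of $B'$, so it is $s/2$-important. By Lemma 5.2, the right side of (5.2) is therefore at most
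$$C\frac mL+C\frac{L^2s}{m^3}+CtL^3u_t(1,s/2).$$
Fix $m/L$ and $s/L$. If $t_La(L)\to0$, the last term tends to zero by Lemma 4.1(a), (4.2) and doubling. Now let $s/L\to0$, and then $m/L\to0$. ∎

## A Proofs of the one-cluster estimates

### A.1 Proof of Lemma 2.1

The argument uses the observation of Aizenman and Burchard [2] that long straight runs are rare. Put $\psi(n)=n\pi(n)$, so that $\pi(s,R)\asymp(s/R)\,\psi(R)/\psi(s)$.

STEP 1: With probability at least $c_0>0$, a self-avoiding open path crosses $\Lambda_{R,12R}$. Choose one, and let $\gamma$ be a subpath that crosses $\Lambda_{6R,7R}$ and stays in it. If there is no such path, set $\gamma=\emptyset$.

Let $s\le R$. If $\gamma$ meets $\Lambda_s(z)$, then the parts of the long path before its first visit and after its last visit to this box give two disjoint arms to distance $R$ from $z$. A nonempty $\gamma$ meets at least $cR/s$ such boxes with $z\in s\mathbb Z^3$. So BK gives $R/s\lesssim(R/s)^3\pi(s,R)^2$, that is,
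$$\psi(s)\lesssim\psi(R).\tag{A.1}$$

More generally, let $\mathcal E$ be a family of paths in $\Lambda_s(z)$, and suppose that some member is open with probability $u\le1/2$. By BK, the maximal number of edge-disjoint subpaths of $\gamma$ in $\mathcal E$ has expectation at most
$$\sum_{k\ge1}u^k\pi(s,R)^2\le2u\,\pi(s,R)^2.\tag{A.2}$$

STEP 2: We show that $\psi(R)\le2\psi(r)$ forces $R/r$ to be bounded. Under this assumption, (A.1) gives $\pi(s,s')\lesssim s/s'$ for $r\le s\le s'\le R$. Fix an absolute constant $K_1$ such that $\pi(s,K_1s)\le1/2$ in this range, and put $h=2K_1r$.

Cut $\gamma$ into consecutive arcs, each ending when it first reaches distance $h$ from its starting point. The last arc may be shorter. A complete arc that starts in $\Lambda_r(z)$ crosses $z+\Lambda_{r,K_1r}$ and stays in $\Lambda_{2h}(z)$. By (A.2), the expected number of arcs is at most $CR/h$.

So, with probability at least $c_0/2$, the path $\gamma$ is nonempty and has at most $2^J$ arcs, where $J$ is deterministic and $2^J\asymp R/h$. On this event, list their endpoints as $x_0,\dots,x_{2^J}$, repeating the last one if necessary.

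A block of level $j$ is a dyadic interval of $2^j$ arcs. Its velocity is its displacement divided by $2^jh$. All velocities have norm at most one, and the top block has velocity of norm at least $2b$, for an absolute $b>0$. Hence, at each level, at least a fraction $b$ of the blocks have velocity of norm at least $b$.

Fix a large integer $k$. Call a block of level $j\ge k$ *straight* if its velocity has norm at least $b$, and is within $2^{-k}$ of the velocity of each of its $2^k$ sub-blocks of level $j-k$.

Let $V_j$ be the velocity of the level-$j$ block containing a uniformly chosen arc. This is a reverse martingale, so $\sum_j\mathbb E|V_{j-k}-V_j|_2^2\le3k$, where the expectation is over the chosen arc. By Markov's inequality, the fractions $\phi_j$ of straight blocks satisfy
$$\sum_{j\in I}\phi_j\ge b|I|-3k8^k\tag{A.3}$$
for every set $I$ of levels. Set $\phi_j=0$ off the event under consideration.

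Take $I=\{j\ge k:2^jh\le R/2\}$. For $j\in I$, put $s=2^jh$ and $w=2^{-k}s$. The sub-block endpoints of a straight block lie within $w$ of equally spaced points on its chord. If the block starts in a given box of radius $s$, there are at most $C2^{6k}$ choices of chord at precision $w$. For each choice, the path must cross $c2^k$ prescribed disjoint annuli with radii $3w$ and $3K_1w$. So such a path is open with probability at most
$$u_k=C2^{6k}2^{-c2^k}.$$

By (A.2), the expected number of straight blocks of level $j$ is at most $Cu_kR/s$. That is, $\mathbb E\phi_j\le Cu_k$. Fix $k$ with $Cu_k\le c_0b/4$. Taking expectations in (A.3) then bounds $|I|$, and hence $R/r$.

STEP 3: We have found $K_2$ with $\psi(K_2r)\ge2\psi(r)$ for all $r$. Together with (A.1), this gives $\psi(s)\lesssim(s/R)^c\psi(R)$. Summing $\psi(s)/s$ proves the lemma. ∎

### A.2 Proof of Lemma 2.2

We first show that any two connected sets $\gamma,\gamma'\subset\Lambda_{3s}$ of diameter at least $s$ satisfy
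$$\mathbb P_q(\gamma\leftrightarrow\gamma'\text{ in }\Lambda_{K_*s})\ge c.\tag{A.4}$$
We may assume that $s$ is large. Choose $x\in\gamma$ and $x'\in\gamma'$ at distance at least $s/2$. For $i\le s/20$, choose $v_i\in\gamma$ at distance $i$ from $x$, and $v_i'\in\gamma'$ at distance $i$ from $x'$. Let $Z$ count the pairs $(i,j)$ with $v_i\leftrightarrow v'_j$ in $\Lambda_{K_*s}$. Goodness gives $\mathbb EZ\gtrsim s^2\pi(s)^2$.

Let $N$ count the $v_i$ connected to $\partial\Lambda_{s/5}(x)$, and define $N'$ similarly. These variables are independent, and $Z\le NN'$. Two of the points $v_i$ at distance $d$ are both counted with probability at most
$$\pi(d/3)^2\,\pi(2d,s/10)\lesssim\pi(d)\pi(s).$$
Since $\|v_i-v_j\|\ge|i-j|$, Lemma 2.1 gives $\mathbb EN^2\lesssim s^2\pi(s)^2$. The same holds for $N'$, and the second moment method proves (A.4).

Now take $k=0$ in the lemma. Applying (H3) first to $X$ and then to $Y$, and using $1-(1-u)^{1/3}\ge u/3$, we get
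$$\mathbb P(X\leftrightarrow Y)\ge\tfrac19\,\mathbb P(X\leftrightarrow\Lambda_s(z_0))\,\mathbb P(Y\leftrightarrow\Lambda_s(z_0))\,\min_{\gamma,\gamma'}\mathbb P(X\cup\gamma\leftrightarrow Y\cup\gamma').$$
Here $\gamma$ and $\gamma'$ are paths to $\Lambda_s(z_0)$ from $X$ and $Y$ respectively. Each of $X\cup\gamma$ and $Y\cup\gamma'$ contains a connected subset of $\Lambda_{3s}(z_0)$ of diameter at least $s$. So the minimum is bounded below by (A.4). Infinite graphs are handled by exhaustion.

Taking $Y=\Lambda_s(z_{i+1})$ in the case just proved gives
$$\mathbb P(X\leftrightarrow\Lambda_s(z_{i+1}))\ge c\,\mathbb P(X\leftrightarrow\Lambda_s(z_i)).$$
Iterate along the corridor, and apply the case $k=0$ at $z_k$. ∎

### A.3 Proof of Lemma 2.3

It suffices to work at $p_c$. We use a renormalization in the spirit of [12, 6]. Define
$$g(n)=\max\mathbb P\big(X\nleftrightarrow\Lambda_n(ne)\text{ in }\Lambda_{2n}\big),$$
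where $e$ ranges over signed coordinate vectors, and $X$ over connected sets that meet both $\Lambda_n$ and $\partial\Lambda_{2n}$. If a connected set $X$ is not contained in $\Lambda_{2n}(z)$, then (H3) gives
$$\mathbb P\big(X\leftrightarrow\Lambda_n(z),\ X\nleftrightarrow\Lambda_n(z+ne)\big)\le g(n)^{1/3}.\tag{A.5}$$
This also holds when open paths are restricted to any region containing $\Lambda_{2n}(z)$.

STEP 1: We claim that $\inf_ng(n)>0$. Let $N=100n$, and take $X,e$ as in the definition of $g(N)$. For $i=1,\dots,6$, walk with steps of length $n$ along $\partial\Lambda_{N+10in}$, from a point of $n\mathbb Z^3$ within distance $n$ of $X$ to the point $(N+10in)e$. Each walk needs a bounded number of steps, and its last box lies in $\Lambda_N(Ne)$. The $2n$-neighbourhoods of the six walks are disjoint. By (A.5) and independence,
$$g(100n)\le\big(Cg(n)^{1/3}\big)^6=C'g(n)^2.$$

If some $g(n)$ were small enough, we would therefore have $1000\sum_jg(100^jn)^{1/3}<1$. Start from $X=\Lambda_{3n}$ and take $1000$ steps in direction $e_1$ at each successive scale $100^jn$. By (A.5), $X$ would be connected to infinity with positive probability. This contradicts $\pi(R)\to0$.

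STEP 2: Two connected sets that both cross $\Lambda_{s,n}$ fail to be connected in $\Lambda_n$ with probability at most $C(s/n)^c$. Indeed, in each large dyadic shell, Lemma 2.2 joins them with probability bounded below, along a corridor contained in that shell.

Take $X,e$ as in the definition of $g(n)$, and a point $x\in X\cap\Lambda_n$. One of the $24$ quarter-faces of $\Lambda_n(x)$, say $Q$, is contained in $\Lambda_n(ne)$. By symmetry and FKG,
$$\mathbb P\big(Q\nleftrightarrow\Lambda_s(x)\text{ in }\Lambda_n(x)\big)\le(1-\pi(s,n))^{1/24}.$$
Apply (H3) in $\Lambda_n(x)$, with source $Q$, intermediate set $\Lambda_s(x)$ and target $X$. We obtain
$$g(n)\le(1-\pi(s,n))^{1/24}+C(s/n)^{c/3}.$$

By Step 1, there is a fixed $\varepsilon>0$ such that $1-\pi(\varepsilon n,n)\ge c$ for all large $n$. Cover $\Lambda_{Mn}$ by boxes of radius $\varepsilon n/2$. By FKG, with probability at least $c(M)$, none of them is connected to distance $n/2$ from its centre. This proves the first assertion, the case of bounded $n$ being immediate. Independence of disjoint shells gives (a), and BK gives a geometric tail for the number in (b). ∎

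## B Proof of Lemma 5.2

STEP 1: *Lengthening the box.* Work in the prism $\mathbb Z\times[-L,L]^2$. Call a vertex $v$ *extremal* if its cluster in the part of the prism inside $\Lambda_{L/2}(v)$ reaches $\partial\Lambda_{L/2}(v)$ and has $v$ as its lexicographically last vertex.

Distinct extremal vertices in a box of radius $L/16$ lie in distinct clusters of the concentric box of radius $L/4$, again within the prism. These clusters have diameter at least $L/8$. So the expected number of extremal vertices in the smaller box is bounded, by Lemma 2.3(b). By translation invariance along the prism, the expected number with $L\le v_1<L+10m$ is at most $Cm/L$.

Such a vertex exists if $\Lambda_L$ is crossed but $[-L,L+10m]\times[-L,L]^2$ is not. Hence lengthening the cube by $5m$ at each end reduces the crossing probability by at most $Cm/L$.

STEP 2: *Moving a side wall.* Consider a box with first coordinate in $[-l-m,l+m]$, upper wall $\{x_2=w\}$, and all side lengths between $L$ and $3L$. We compare it with the box obtained by shortening it to $[-l,l]$ and lowering this wall to $w-s$.

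Extend the first box infinitely in the $x_2$ direction. Divide its edges into layers: layer $k$ consists of the edges contained in $\{x_2\le w+ks\}$ but not in $\{x_2\le w+(k-1)s\}$. Order the edges layer by layer, periodically. Within each layer, put last the edges contained in $\{|x_1|\le l\}$.

Call an open edge with lexicographically first endpoint $z$ *merging* if, using only earlier edges of $\Lambda_m(z)$, its endpoints lie in distinct clusters that both reach $\partial\Lambda_m(z)$.

As the edges are added in order, each merging edge in a box of radius $m/8$ unites two clusters of diameter at least $m/4$ in the concentric box of radius $m/2$. The number of such unions is at most the number of leaves in the forest that records them. These leaves are disjoint open connected sets of diameter at least $m/4$, so Lemma 2.3(b) bounds their expected number. By periodicity, one layer contains on average at most $C(L/m)^2(s/m)$ merging edges.

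Suppose that the first box is crossed and the second is not. Then the crossing of the first box appears when an edge of layer $0$ contained in $\{|x_1|\le l\}$ is added. This edge is at distance at least $m$ from both end faces, so it is merging. The loss of probability is therefore at most $CL^2s/m^3$.

Start from the box obtained in Step 1, and apply this to its four side walls in turn. The resulting box is $B$. ∎
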